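\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bd}{\mathbf d}
\newcommand{\br}{\mathbf r}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
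\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\PT}{PT}

\title[Integrality of refined GV invariants]{Integrality of refined Gopakumar--Vafa invariants of toric Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the refined Gopakumar--Vafa integrality conjecture for all toric Calabi--Yau threefolds: the refined BPS series extracted from the Nekrasov--Okounkov partition function are Laurent polynomials with integer coefficients. We also prove the expected parity rule for the spins, and positivity with respect to the left spin.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth quasi-projective toric Calabi--Yau threefold. Let $\kappa$ be the torus weight of its volume form and put $y=\kappa^{1/2}$. The K-theoretic stable pairs series of Nekrasov and Okounkov \cite{NO} is
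\[
\PT(X)=\sum_{\beta,n}(-q)^nQ^\beta\,\chi\bigl(P_n(X,\beta),\widehat\cO^{\mathrm{vir}}\bigr).
\]
The \emph{refined BPS series} $\Omega_\beta$ are the Laurent series in $q$ determined by
\begin{equation}\label{eq:gv}
\PT(X)=\Exp\Bigl[-\frac{q}{(1-qy)(1-q/y)}\sum_{\beta\ne0}\Omega_\beta Q^\beta\Bigr].
\end{equation}
Here $\Exp[\sum c_it_i]=\prod(1-t_i)^{-c_i}$ for monomials $t_i$ in $q$, $y$, $Q$ and the torus weights. For $j\in\frac12\Z_{\ge0}$ write $\chi_j(x)=x^{-2j}+x^{-2j+2}+\dots+x^{2j}$.

The refined Gopakumar--Vafa conjecture originates in \cite{HIV,IKV}. Formulations in terms of stable pairs are in \cite{CKK,NO} and \cite[\S1.3]{BS}, and the parity rule is from \cite{HMMO}. It is useful to separate two statements.

\begin{conjecture}[Part 1]
Suppose all curves of class $\beta$ lie in a fixed compact subset of $X$. Then
\begin{equation}\label{eq:spins}
\Omega_\beta=\sum_{j_L,j_R}(-1)^{2j_L+2j_R}N^\beta_{j_L,j_R}\,\chi_{j_L}(q)\chi_{j_R}(y)
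\end{equation}
with integers $N^\beta_{j_L,j_R}$, almost all zero. There is a divisor $\sB$, independent of $\beta$, such that $N^\beta_{j_L,j_R}=0$ unless $2j_L+2j_R+1\equiv\sB\cdot\beta\pmod 2$.
\end{conjecture}

In examples the coefficients of $\PT(X)$ are rational functions of $q$ whose poles grow in number and order with $\beta$. Part 1 says that only two simple poles survive in the plethystic logarithm.

\begin{conjecture}[Part 2]
The integers $N^\beta_{j_L,j_R}$ are non-negative.
\end{conjecture}

At $y=1$, integrality and finiteness were proved by Peng \cite{Pe} and Konishi \cite{Ko}. Local del Pezzo surfaces can be approached through moduli of one-dimensional sheaves, see \cite{MS,KPS,Z2}. For general toric $X$ the refined statement has, to our knowledge, remained open. It is taken as a hypothesis in \cite[\S7.2]{Z1}, for instance.

Our main result is Part 1 for every toric $X$ (Corollary \ref{cor:main}). If the fan has convex support, we also remove the compactness assumption, except for classes coming from a single side of the toric polygon. We do not prove Part 2, but we prove the weaker inequalities
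\begin{equation}\label{eq:partial}
\sum_{j_R\ge j}N^\beta_{j_L,j_R}\ge0\qquad\text{for all }j_L,\,j.
\end{equation}
All this follows from Theorem \ref{thm:main}, which needs no compactness. It concerns an arbitrary limit of the torus weights with $\kappa$ fixed, and it treats each torus-invariant cycle separately. The proof has two ingredients.

\subsection{Flops}
The refined topological vertex of \cite{IKV} requires a preferred direction. Most toric threefolds have none, local $\mathbb P^2$ being the first example \cite{IK}. After enlarging $X$ one can always create a preferred direction by flops, so we prove a flop formula valid in every limit (Theorem \ref{thm:flop}). For the unrefined vertex this is due to Konishi and Minabe \cite{KM}, and in the presence of a preferred direction to Taki \cite{Ta} and Awata and Kanno \cite{AK}. Our argument is a version of Young's dimer shuffling \cite{Yo}; see \cite{NN} for the underlying wall-crossing and \cite{DG,Na} for earlier refinements. The new point is that the index in an arbitrary limit, although quadratic, changes linearly within one shuffle.

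\subsection{Factorization}
With a preferred direction, the partition function is a sum over tuples of partitions (Proposition \ref{prop:strips}). The closest earlier result on such sums is Mellit's theorem \cite{Me} that the plethystic logarithms of the Hausel--Letellier--Villegas kernels have denominator $(1-q_1)(1-q_2)$. We prove the same property for our sums, together with a sign rule (Theorem \ref{thm:fact}). We follow the scheme of Okounkov's factorization lemma \cite[\S5.3]{Ok}, \cite{Re}, but carry it out among the perverse coherent sheaves of \cite{AB}. This controls the signs. An extra step is needed because the Ext bundle of \cite{CO} factorizes only up to unipotent automorphisms.

\section{Notations}
A \emph{diagram} $\cT$ is a finite set of lattice triangles of area $\frac12$ in $\mathbb R^2$ which meet along common faces. The cone over $\cT$ is the fan of a toric Calabi--Yau threefold $X$. An \emph{edge} is a side shared by two triangles; edges correspond to compact invariant curves. If $e$ has ends $p_1,p_2$ and opposite vertices $p_3,p_4$, we identify the class of the curve with the affine relation
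\[
[e]=p_3+p_4+m_ep_1+m'_ep_2,\qquad m_e+m_e'=-2.
\]
Its coefficients are the intersection numbers with the toric divisors. For $\bd=(d_e)$ put $[\bd]=\sum d_e[e]$.

Let $\sB$ be the sum of the divisors at the points of $2\Z^2$. If $m_e$ is even, then $p_3\equiv p_4$ modulo $2$. If $m_e$ is odd, the four points are distinct modulo $2$. Hence $\sB\cdot[e]\equiv m_e\pmod2$.

The character group $M$ of the torus is the group of integral affine functions on the plane, written multiplicatively, and $\kappa$ is the constant function with value one. A bar inverts all monomials, and $F|_1$ is the sum of the coefficients of $F$. Finite sets of monomials are identified with their characters. The chart of a triangle $v$ has as coordinates the barycentric coordinates $x_1,x_2,x_3$ of $v$, so $x_1x_2x_3=\kappa$. Put $\Pi_v=\prod(1-x_i)$.

By an \emph{ideal} $I$ we mean the ideal sheaf of an invariant proper subscheme of dimension at most one. It is a collection of monomial ideals $I_v$ whose asymptotic partitions agree along the edges and are empty along the other sides. Let $d_e(I)$ be the size of the partition on $e$, and let $P_v=\Pi_v\ch I_v$. By \cite{MNOP}, the Euler characteristic of $\cO/I$ and the virtual tangent space are
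\begin{equation}\label{eq:nT}
n(I)=\sum_v\frac{1-P_v}{\Pi_v}\Big|_1,\qquad T_I=\sum_v\frac{1-P_v\bar P_v}{\Pi_v}=-\bar\kappa\,\bar T_I.
\end{equation}
Both sums are Laurent polynomials.

A \emph{slope} $\sigma$ is a total group order on $M/\kappa^\Z\cong\Z^2$. It defines $\sgn:M\to\{0,\pm1\}$, which we extend linearly. Put $\ind I=\frac12\sgn T_I$. We use the variables
\[
p=-q,\quad \eta=-y,\quad q_1=qy,\quad q_2=y/q,\quad S=(1-q_1)(1-q_2).
\]
The prefactor in \eqref{eq:gv} equals $y/S$. With an independent variable $Q_e$ for each edge, define $\Omega^\sigma_\bd\in\Z[y^{\pm1}]((q))$ by
\begin{equation}\label{eq:Z}
\tilde Z_\cT=\sum_Ip^{n(I)}\eta^{\ind I}Q^{\bd(I)},\qquad
Z_\cT=\frac{\tilde Z_\cT}{\tilde Z_\cT|_{Q=0}}=\Exp\Bigl[\frac yS\sum_{\bd\neq0}\Omega^\sigma_\bd Q^\bd\Bigr].
\end{equation}
We set $\Omega^\sigma_\bd=0$ if some $d_e<0$. The inverse of $\Exp$ is denoted by $\Log$.

Partitions are subsets of $\Z_{\ge0}^2$. The arm $a$ and the leg $l$ of a box are measured along the first and the second axis. Put
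\[
D_\lambda=1-S\sum_{(i,j)\in\lambda}q_1^iq_2^j,\qquad
E_{\lambda\mu}=\frac{1-\bar D_\lambda D_\mu}{S},
\]
\[
\nabla_\lambda=\prod_{(i,j)\in\lambda}(-q_1^iq_2^j),\qquad
\Theta_\lambda=\prod_{\square\in\lambda}(1-q_1^{a+1}q_2^{-l})(1-q_1^{-a}q_2^{l+1}).
\]
The standard formula for the tangent space to the Hilbert scheme of $\C^2$ is
\begin{equation}\label{eq:armleg}
E_{\lambda\lambda}=\sum_{\square\in\lambda}\bigl(q_1^{-a-1}q_2^{l}+q_1^{a}q_2^{-l-1}\bigr).
\end{equation}

\section{Flop formula}
Fix any slope. Suppose the two triangles at an edge $e_0$ form a parallelogram, and let $\cT^+$ be obtained by replacing $e_0$ with the other diagonal $e_0^+$. Given $\bd$, let $\bd^+$ agree with $\bd$ on the other edges and satisfy
\[
d_{e_0}+d^+_{e_0^+}=\sum_{e\text{ a side of the parallelogram}}d_e .
\]
The flop adds $[e_0]$ to the class of each side, and $[e_0^+]=-[e_0]$. Hence $[\bd^+]=[\bd]$.

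\subsection{States}
Attach variables $b_1,b_2$ of degree $-1$ to the ends of $e_0$, and variables $a_1,a_2$ of degree $1$ to the other two corners. Taking values at the corners identifies $M$ with the Laurent monomials of degree $0$, and $\kappa=a_1a_2b_1b_2$. Let $\cM_m$ be the set of ordinary monomials of degree $m$. Write $i'=3-i$. The two triangles of $\cT$ give the resolved conifold $Y=\operatorname{Proj}\bigoplus_{m\ge0}\C\cM_m$. Its charts have coordinates $a_{i'}/a_i$, $a_ib_1$, $a_ib_2$, and we index them by $i=1,2$.

Fix the monomial ideals in all the other charts. This fixes a partition $\lambda_{ij}$ along each axis $a_ib_j$. Let $K^0_m\subset\cM_m$ consist of the monomials in which, for all $i,j$, the pair of exponents of $a_{i'},b_{j'}$ lies outside $\lambda_{ij}$.

\begin{defn}
A \emph{layer} of degree $m$ is a subset of $\cM_m$ which is stable under multiplication by all $a_ib_j$ and differs from $K_m^0$ by a finite set. A \emph{state} of level $m$ is a pair of layers $(K_m,K_{m+1})$ with $a_iK_m\subset K_{m+1}$ and $b_jK_{m+1}\subset K_m$ for all $i,j$.
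\end{defn}

A layer is automatically contained in $K^0_m$. For a layer $K$ put
\[
aK=a_1K\cup a_2K,\qquad (K:a)=\{x:\ a_1x,\,a_2x\in K\},
\]
and define $bK$ and $(K:b)$ likewise. These are again layers. Indeed, all but finitely many monomials of a given degree contain high powers of some $a_i$ and some $b_j$, and multiplying or dividing by these two variables does not affect membership in $K^0$.

For a state of level $m$ define $P_1,P_2$ by
\begin{equation}\label{eq:P}
\ch K_k=\sum_i P_i\,a_i^k/\Pi_i\qquad(k=m,\,m+1).
\end{equation}
Then define $n$, $T$ and $\ind$ by \eqref{eq:nT}. Let $L_{ij}$ be the character of $\lambda_{ij}$ in the variables $a_{i'}/a_i,\ a_ib_{j'}$, and define $d$ by
\begin{equation}\label{eq:delta}
\delta_k=\sum_i\frac{(1-P_i)a_i^k}{\Pi_i}-\sum_{i,j}\frac{a_i^kL_{ij}}{1-a_ib_j},\qquad \delta_k|_1=\delta_0|_1+kd .
\end{equation}
The \emph{weight} of the state is $p^n\eta^{\ind}Q_0^d$, where $Q_0=Q_{e_0}$.

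An ideal $I$ gives a state for each $m\gg0$, with $K_k$ the set of monomials in $H^0(Y,I(k))$. By localization and Serre vanishing, this state has the same $P_i$ as $I$. So $T$ and $\delta_k$ are Laurent polynomials, $d=d_{e_0}(I)$, and $P_i-1$ vanishes to second order at the identity of the torus. We will see below that the weight makes sense for every state.

Put $f=\ch K_m$ and $g=\ch K_{m+1}$. Solving \eqref{eq:P} gives
\[
P_i=a_i^{-m-1}(1-a_ib_1)(1-a_ib_2)(g-a_{i'}f),
\]
and substitution gives
\begin{equation}\label{eq:Phi}
\begin{split}
\sum_i\frac{P_i\bar P_i}{\Pi_i}={}&(1-\bar\kappa)(f\bar f+g\bar g)
+\bigl(\bar\kappa(a_1+a_2)-\bar b_1-\bar b_2\bigr)f\bar g\\
&+\bigl(\bar\kappa(b_1+b_2)-\bar a_1-\bar a_2\bigr)g\bar f .
\end{split}
\end{equation}

\subsection{Shuffling}
Fix a layer $K$ of degree $m$ with character $f$. Consider the finite subsets of $\cM_{m+1}$
\[
U=(K:b)\setminus aK,\qquad V=a_1a_2\bigl((K:a)\setminus bK\bigr).
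\]
The states containing $K$ are
\[
(K,\ aK\cup A)\ \text{ for }A\subset U,\qquad
\bigl((K:a)\setminus \bar a_1\bar a_2A,\ K\bigr)\ \text{ for }A\subset V.
\]
Since $a_1K\cap a_2K=a_1a_2(K:a)$, and likewise for $b$, we have
\begin{equation}\label{eq:incl}
\begin{split}
\ch aK&=(a_1+a_2)f-a_1a_2\ch(K:a),\\
\ch bK&=(b_1+b_2)f-b_1b_2\ch(K:b).
\end{split}
\end{equation}
The first identity shows that the two states with $A=\emptyset$ have the same $P_i$. In both families, a general $A$ adds $Aa_i^{-m-1}(1-a_ib_1)(1-a_ib_2)$ to $P_i$. It therefore subtracts $A(a_1^{k-m}-a_2^{k-m})/(a_1-a_2)$ from $\delta_k$, so $n$ increases by $m|A|$ and $d$ decreases by $|A|$. By \eqref{eq:Phi} with $g=\ch aK$, it subtracts from $T$ the expression
\[
(1-\bar\kappa)A\bar A+\bar AW-\bar\kappa A\bar W,
\]
where $W=(1-\bar\kappa)g+(\bar\kappa(a_1+a_2)-\bar b_1-\bar b_2)f$. Computing $W$ first from \eqref{eq:incl} and then from \eqref{eq:P}, we find
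\begin{equation}\label{eq:W}
W=\bar\kappa V-U=\bar b_1\bar b_2\,\frac{P_1a_1^m-P_2a_2^m}{a_1-a_2},
\end{equation}
where the $P_i$ are those of the state $(K,aK)$.

All these changes are Laurent polynomials, and the change in $P_i$ vanishes to second order at the identity. Repeatedly replacing $(K_m,K_{m+1})$ by $(K_{m+1},aK_{m+1})$ turns any state into the state of an ideal, by Serre's theorem. Hence the weight is defined for all states, and $P_i-1$ always vanishes to second order. Evaluating \eqref{eq:W} at the identity now gives $|V|-|U|=m$.

We have also shown that each $x\in A$ multiplies the weight by
\[
Q_0^{-1}p^m\eta^{s(x)},\qquad s(x)=\sgn\bigl(\bar x(U-V)\bigr).
\]
Let $Z_m$ be the sum of the weights of the states of level $m$.

\begin{lem}\label{lem:shuffle}
For $m\ge0$ we have
\[
Z_{m-1}=Z_m\prod_{c=0}^{m-1}\bigl(1+Q_0^{-1}p^m\eta^{2c+1-m}\bigr).
\]
\end{lem}
\begin{proof}
Put $\xi=Q_0^{-1}p^m$. We must show, for each $K$, that
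\[
\prod_{x\in V}(1+\xi\eta^{s(x)})\Big/\prod_{x\in U}(1+\xi\eta^{s(x)})
\]
is the stated product. If $x\in U$ then $\kappa^kx\in aK$ for $k>0$, so the elements of $U$ are distinct modulo $\kappa^\Z$. The same holds for $V$. An element of $U$ and an element of $V$ which agree modulo $\kappa^\Z$ cancel, both in $s$ and in the quotient. Discard such pairs.

List the remaining elements in the order given by the slope. Read elements of $V$ as up steps and elements of $U$ as down steps. This is a walk from height $0$ to height $m$, and a step between heights $c$ and $c+1$, in either direction, has $s(x)=2c+1-m$. Opposite steps cancel, leaving one up step for each $c=0,\dots,m-1$.
\end{proof}

\subsection{Comparison of the two resolutions}
At level $0$, the number $n$ is a constant plus $|K_0^0\setminus K_0|$. So $n$ is bounded below, say by $n_0$, and takes each value finitely often. As series in $p,\eta,Q_0$, everything in Lemma \ref{lem:shuffle} has non-negative coefficients. Hence the same holds at all levels $m\geq0$, with the same $n_0$.

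A state with $A\ne\emptyset$ then has $n\ge n_0+m$. For fixed $n$ and large $m$, the map $((K:a),K)\mapsto(K,aK)$ is therefore a weight-preserving bijection from level $m-1$ to level $m$. Sequences of layers $(K_m)_{m\gg0}$ with $K_{m+1}=aK_m$ are the same as ideals on $Y$ with legs $\lambda_{ij}$. So $Z_m$ converges to the sum $Z_\infty$ over these ideals, and
\begin{equation}\label{eq:limit}
Z_{-1}=Z_0=Z_\infty\prod_{m\ge1}\prod_{c=0}^{m-1}(1-Q_0^{-1}q^my^{2c+1-m})=Z_\infty\Exp[yQ_0^{-1}/S].
\end{equation}

The same construction applies to $\cT^+$, with $a$ and $b$ exchanged and degrees negated. Its states of level $-1$ are our states $(K_0,K_1)$ of level $0$. We compare the two weights of such a state.

For $k=0,1$, the sum $\sum_ia_i^k/\Pi_i$ and its counterpart $\sum_jb_j^{-k}/\Pi^+_j$ both equal $\ch\cM_k$. Also, \eqref{eq:Phi} is invariant under $(a,f)\leftrightarrow(b,g)$. Hence $n^+=n$ and $T^+=T$. By \eqref{eq:delta},
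\[
\delta_k-\delta^+_{-k}=\sum_{i,j}\frac{b_j^{-k}L^+_{ij}-a_i^kL_{ij}}{1-a_ib_j}\qquad(k=0,1).
\]
Each summand $\Xi_k$ is a Laurent polynomial, and $\Xi_1=\bar b_j(\Xi_0+L_{ij})$. Hence $d+d^+=\sum|\lambda_{ij}|$.

Now sum \eqref{eq:limit} and its counterpart over the ideals in the other charts. Identifying $Q^{\bd^+}$ with $Q^\bd$, we obtain
\[
\tilde Z_\cT\,\Exp[-yQ_0/S]=\tilde Z_{\cT^+}\Exp[-yQ_0^{-1}/S]
\]
in $\Z[y^{\pm1},Q_0^{\pm1}]((q))[[Q_e:e\ne e_0]]$. Taking $\Log$ proves the following.

\begin{thm}[Flop formula]\label{thm:flop}
For every slope, $\Omega^\sigma_\bd(\cT)=\Omega^\sigma_{\bd^+}(\cT^+)$ if $\bd$ is not a multiple of $e_0$. Moreover $\Omega^\sigma_{e_0}=1$, and $\Omega^\sigma_{ke_0}=0$ for $k>1$.
\end{thm}

\section{Strips}\label{sec:strips}
In this section $\cT$ triangulates a convex polygon, and each triangle lies in a vertical strip of width one. For $w\in M$ let $\ell(w)$ be its vertical derivative. The slope is lexicographic: $\sgn w$ is the sign of $\ell(w)$, or of the horizontal derivative if $\ell(w)=0$. Here $Z_\cT$ is known to be computed by the refined vertex \cite{NO,Ar}. Since the signs matter to us, we derive the formula we need, using the slicing method of \cite{ORV}. In characters we set $\kappa=1$, which does not affect $\sgn$.

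\subsection{Slices}
In a triangle $v$, let $x_1$ and $x_2$ belong to the upper and the lower end of the vertical side. Then $\ell(x_1)=1$, $\ell(x_2)=-1$, $\ell(x_3)=0$. Put $\epsilon_v=\sgn x_3$. The unordered pair of functions $\{x_3,x_1x_2\}$ is the same for all triangles of a strip; call it $\{u_+,u_-\}$, so that $x_3=u_{\epsilon_v}$.

Order the triangles of each strip from top to bottom. The $x_1$-axis of one triangle is the $x_2$-axis of the next. For $v\le v'$ in one strip, let $Q_{vv'}$ be the product of $Q_e$ over the edges between them. Then
\begin{equation}\label{eq:eps}
\epsilon_v\epsilon_{v'}=\prod_{e\text{ between }v,\,v'}(-1)^{m_e}.
\end{equation}
For a vertical edge, $m_e$ denotes the coefficient of its upper end in $[e]$.

Fix the partitions $\lambda_e$ on the vertical edges, and let $I^0$ be the ideal with only these legs. Let $\lambda_v$ be the partition on the vertical side of $v$; it is empty if that side is on the boundary. The part of $I^0_v$ with $\ell=j$ is $g_j\C[u_+,u_-]$, where the monomials $g_j$ in $x_1,x_2$ trace the border of $\lambda_v$. Call $j$ a \emph{right step} if $g_{j+1}=x_1g_j$, and a \emph{down step} if $g_j=x_2g_{j+1}$. Let $\alpha_j$ be the number of right steps before $j$, and $\beta_j$ the number of down steps after $j$. Then
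\begin{equation}\label{eq:steps}
\sum_{\text{right}}q_1^{\alpha_j}q_2^{\beta_j}=\frac{D_{\lambda_v}}{1-q_1},\qquad
\sum_{\text{down}}q_1^{-\alpha_j}q_2^{-\beta_j}=\frac{\bar D_{\lambda_v}}{1-\bar q_2}.
\end{equation}

Let $I\subset I^0$ have the same partitions on vertical edges. The part of $I^0_v/I_v$ with $\ell=j$ is $g_j$ times a partition $\pi_{v,j}$ in $u_+,u_-$. The ideal condition says that boxes are added at down steps and removed at right steps, at most one in each line of direction $x_1x_2$. The sequences for consecutive triangles join up, and along a strip they begin and end with $\emptyset$. Put $n_{v,j}=|\pi_{v,j+1}|-|\pi_{v,j}|$. The sum of these numbers over a strip is zero.

\begin{lem}\label{lem:weight}
The weight $p^n\eta^{\ind}$ of $I$ is that of $I^0$ times
\[
\prod_{v,j}(q_1^{\alpha_j}q_2^{\beta_j})^{-n_{v,j}}\,(p\eta^{-\epsilon_v})^{|n_{v,j}|/2}.
\]
\end{lem}
\begin{proof}
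First consider the terms of $T_I$ with $\ell=0$. We have
\[
-P_v\bar P_v/\Pi_v=(1-\bar x_3)\,\ch(\bar x_2I_v/I_v)\,\overline{\ch(I_v/x_1I_v)}.
\]
Expand in increasing powers of $\ell$. The term with $\ell=0$ is a sum over $j$ of $(1-\bar x_3)\cB\bar\cA$, where $\cA$ and $\cB$ are the parts of $I_v/x_1I_v$ and $\bar x_2I_v/I_v$ with $\ell=j+1$. For the unit ideal these products vanish, so $1/\Pi_v$ contributes nothing.

The union $\cA\sqcup\cB$ is the rim of a monomial ideal in $u_+,u_-$. Up to a common factor it consists of distinct powers $x_3^k$, and $x_3^k\in\cA$ implies $x_3^{k+1}\notin\cB$. So $\sgn((1-\bar x_3)x'\bar x)=0$ for all $x\in\cA$, $x'\in\cB$. One of the two sets has $|n_{v,j}|$ elements, and the other contains a tail $x_3^L/(1-x_3)$ with $L\gg0$. The tail contributes $x_3^{-L}\cB$ or $-x_3^{L-1}\bar\cA$. In both cases $\sgn$ equals $-\epsilon_v|n_{v,j}|$.

To handle $\ell\ne0$, specialize $w\mapsto s^{\ell(w)}$. Put $F_v=\ch(I^0_v/I_v)$ and $D_v=D_{\lambda_v}(x_1,x_2)$. Then
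\[
T_I-T_{I^0}=\sum_v\bigl(F_v\bar D_v-\bar F_vD_v+\Pi_vF_v\bar F_v\bigr).
\]
The last term specializes to zero, and $F_v$ specializes to $\sum_jn_{v,j}s^{j+1}/(1-s)$. By \eqref{eq:steps},
\[
\sum_vF_v\bar D_v\ \longmapsto\ \sum_{v,j}n_{v,j}\sum_{i\text{ down}}s^{j-i}.
\]
Since $\sum n_{v,j}=0$, we may subtract $\sum_{i<j}s^{j-i}$ from each inner sum. What remains is a Laurent polynomial with $\sgn=-\alpha_j-\beta_j$. Thus
\[
\ind I-\ind I^0=-\sum_{v,j}\bigl(n_{v,j}(\alpha_j+\beta_j)+\tfrac12\epsilon_v|n_{v,j}|\bigr).
\]
Finally, $n(I)-n(I^0)=\sum_vF_v|_1=-\sum n_{v,j}(j+\frac12)$. Here $j=\alpha_j-\beta_j$ for a right step and $j+1=\alpha_j-\beta_j$ for a down step. So this difference is $\sum\bigl(-n_{v,j}(\alpha_j-\beta_j)+\frac12|n_{v,j}|\bigr)$. Now use $q_1=p\eta$ and $q_2=\eta/p$.
\end{proof}

\subsection{Summation}
Put $c_{vv'}=y^{1-(\epsilon_v+\epsilon_{v'})/2}Q_{vv'}$.

\begin{prop}\label{prop:strips}
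With $e$ running over the vertical edges and $v<v'$ over pairs of triangles in a common strip,
\[
Z_\cT=\sum_{(\lambda_e)}\prod_e\frac{(y^{-m_e}Q_e)^{|\lambda_e|}\,\nabla_{\lambda_e}^{-m_e-1}}{\Theta_{\lambda_e}}
\Exp\Bigl[\sum_{v<v'}\epsilon_v\epsilon_{v'}c_{vv'}\Bigl(E_{\lambda_v\lambda_{v'}}-\frac1S\Bigr)\Bigr].
\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:weight} and the Pieri and Cauchy formulas, the sum over the $\pi_{v,j}$ is a product. It has one factor for each down step $j$ at $v$ followed by a right step $j'$ at $v'$ in the same strip. With
\[
t=p\eta^{-(\epsilon_v+\epsilon_{v'})/2}Q_{vv'}\,q_1^{\alpha_{j'}-\alpha_j}q_2^{\beta_{j'}-\beta_j},
\]
the factor is $(1-t)^{-1}$ if $\epsilon_v=\epsilon_{v'}$, and $1+t$ otherwise. Since $t$ is $\epsilon_v\epsilon_{v'}$ times a monomial in $q,y,Q$, the factor is $\Exp[t]$ in both cases. By \eqref{eq:steps}, the sum of $t$ over all $j,j'$ is $\epsilon_v\epsilon_{v'}c_{vv'}(E_{\lambda_v\lambda_{v'}}-1/S)$.

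For $v=v'$ we must omit the pairs with $j'<j$. They correspond to the boxes of $\lambda_v$ and have $t=c_{vv}q_1^{-a-1}q_2^l$. The term $-c_{vv}/S$ disappears on dividing by $\tilde Z_\cT|_{Q=0}$. By \eqref{eq:armleg}, the two triangles at a vertical edge with partition $\lambda$ leave the factor
\[
\prod_{\square\in\lambda}\frac1{(1-q_1^aq_2^{-l-1})(1-q_1^{a+1}q_2^{-l})}=\frac1{\Theta_\lambda}\prod_{\square\in\lambda}(-q_1^{-a}q_2^{l+1}).
\]

It remains to include the weight of $I^0$. The two charts at this edge are $(x_1,x_2,x_3)$ and $(x_1x_3^{-m},x_2x_3^{-m'},\bar x_3)$. In \eqref{eq:nT}, a monomial $x_1^ix_2^j$ in the character of $\lambda$, or in $E_{\lambda\lambda}(x_1,x_2)$, therefore contributes $1-mi-m'j$ monomials with $\ell=i-j$, counted with sign. Using \eqref{eq:armleg}, the edge contributes $\sum_\square(1-ma-m'l)$ to $n(I^0)$ and $\sum_\square(-ma+m'l-m-1)$ to $\ind I^0$. Its weight is $\prod_\square p\eta^{-m-1}q_1^{-ma}q_2^{m'l}$. The product with the previous factor is $y^{-m|\lambda|}\nabla_\lambda^{-m-1}/\Theta_\lambda$.
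\end{proof}

\subsection{Example}
The edges $e_1,e_2,e_3$ of local $\mathbb P^2$ join the origin to $(0,1)$, $(1,0)$, $(-1,-1)$. Add a triangle with the new vertex $(0,-1)$ and flop. We get a diagram with two strips, whose vertical edges $e_1$ and $e_0^+$ have $m=1$ and $m=-1$. The cycles $e_1,e_2,e_3$ become $e_1$, $e_2+e_0^+$, $e_3+e_0^+$. Since $E_{\emptyset\square}=1$, Proposition \ref{prop:strips} gives them the values $\Omega^\sigma=y^{-2}$, $1$, $y^2$. The sum is $\chi_1(y)$, the expected contribution of the plane of lines.

\section{Factorization}
Fix a finite set of \emph{colours} $e$ with integers $k_e$, and a finite set of \emph{arrows} $h$ between colours with signs $\varepsilon_h$. The source $h'$ or the target $h''$ of an arrow may be missing, in which case the corresponding partition is empty. Consider
\[
\mathcal Z=\sum_{(\lambda_e)}\prod_e\frac{z_e^{|\lambda_e|}\nabla_{\lambda_e}^{k_e}}{\Theta_{\lambda_e}}
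\Exp\Bigl[\sum_h\varepsilon_hc_hE_{\lambda_{h'}\lambda_{h''}}\Bigr]\in\mathbb Q(q_1,q_2)[[z,c]].
\]

\begin{thm}\label{thm:fact}
The coefficient of $\prod z_e^{n_e}\prod c_h^{r_h}$ in $S\Log\mathcal Z$ equals
\[
-\prod_e(-1)^{(k_e+1)n_e}\prod_h\varepsilon_h^{r_h}
\]
times the character of a finite-dimensional representation of $\GL_2$.
\end{thm}

The proof occupies the rest of this section.

\subsection{Perverse and balanced complexes}
Call a bounded coherent complex $\cF$ on a smooth variety \emph{perverse} if for all $i$
\[
\operatorname{codim}\operatorname{supp}\cH^i(\cF)\ge2i,\qquad
\operatorname{codim}\operatorname{supp}\cH^i(\cF^\vee)\ge2i-1 .
\]
Here $\cF^\vee$ is the derived dual. By \cite[\S3]{AB}, applied to the perversity $\lfloor\operatorname{codim}/2\rfloor$, these complexes form the heart of a $t$-structure, also equivariantly. Smooth pullback is exact on this heart. Its objects have no negative local Ext groups, so objects and morphisms glue in the smooth topology \cite[\S3.2]{BBD}. Subobjects and filtrations will be taken in the heart, while $\cH^i$ and $\tau$ refer to the usual $t$-structure.

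Call $\cF$ \emph{balanced} if both codimensions are at least $2i$. Balanced complexes are closed under extensions and external products. So $\boxtimes$ preserves their short exact sequences. For filtrations with balanced quotients, the associated graded of a product filtration is the product of the associated graded objects.

Let $J$ be a non-empty finite coloured set. Write $\Delta\subset(\C^2)^J$ for the small diagonal, $U$ for its complement, and $\nu=|J|-1$. Equivariance on $(\C^2)^J$ refers to $G\times\Aut J$, where $G=\GL_2\ltimes\C^2$. The coordinate functions on $\C^2$ have characters $q_1,q_2$.

\begin{lem}\label{lem:perv}
Let $\cF$ be an equivariant perverse complex on $(\C^2)^J$.
\begin{enumerate}
\item If $\cF|_U$ is balanced, so is $\cF$. If $\cF|_U=0$, then $\cF$ has a finite filtration with quotients $W\otimes\cO_\Delta[-\nu]$, where each $W$ is a finite-dimensional representation of $\GL_2\times\Aut J$.
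\item A perverse complex in degrees $<\nu$ has no non-zero quotient supported on $\Delta$, equivariant or not.
\item $\tau_{<\nu}\cF$ is a subobject of $\cF$, and the quotient $\cH^\nu(\cF)[-\nu]$ is supported on $\Delta$.
\item Each equivariant subobject of $\cF|_U$ has a unique extension to a subobject of $\cF$ in degrees $<\nu$, called its minimal extension. A morphism which respects given subobjects on $U$ respects their minimal extensions.
\end{enumerate}
\end{lem}
\begin{proof}
Every non-empty closed $G$-invariant subset contains $\Delta$, which is a single orbit of even codimension $2\nu$. This gives the first claim of (1). It also shows that $\cF$ lies in degrees $\le\nu$ and that $\cH^\nu(\cF)$ is supported on $\Delta$.

By local duality, any perverse complex supported on $\Delta$ lies in degrees $\ge\nu$. This gives (2). An equivariant sheaf supported on $\Delta$ is filtered, by powers of the ideal of $\Delta$, with quotients $W\otimes\cO_\Delta$. So it becomes balanced when placed in degree $\nu$. This completes (1), and (3) follows from the truncation triangle.

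For (4), extend the inclusion to a morphism of complexes with target $\cF$ \cite[\S2.2]{AB}. Take the image of its zeroth perverse cohomology and apply $\tau_{<\nu}$. Uniqueness and the last claim follow from (2).
\end{proof}

\subsection{Systems}
\begin{defn}
A \emph{system} assigns to each $J$ and each degree $\br=(r_h)\ge0$ an equivariant balanced complex $\cF_{J,\br}$ on $(\C^2)^J$, functorially in bijections of coloured sets. For each linear form $l$ on $\C^2$, it is equipped with graded isomorphisms
\[
\gamma_l:\cF_{J'\sqcup J''}\to\cF_{J'}\boxtimes\cF_{J''}
\]
over the open set where $l$ separates the points of $J'$ from those of $J''$. They depend algebraically and equivariantly on $l\in\mathbb P^1$, and for fixed $l$ they are associative and commutative. The system is \emph{strict} if $\gamma_l=\gamma_{l'}$ wherever both are defined.
\end{defn}

Commutativity includes Koszul signs. If $J$ has $n_e$ elements of colour $e$, then $\cF_{J,\br}$ is even or odd according to the sign $\prod(-1)^{k_en_e}\prod\varepsilon_h^{r_h}$. The \emph{series} of a system is the sum, over $\br$ and the isomorphism classes of $J$, of the supercharacters of $\chi(\cF_{J,\br})^{\Aut J}$ times $\prod z_e^{n_e}\prod c_h^{r_h}$, with constant term $1$.

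We construct a system with series $\mathcal Z$. Let $R$ be the coordinate ring of $\C^2$ and $L$ the space of linear forms. For finite-dimensional quotient rings $V,V'$ of $R$, let $K^\bullet=\Hom(V,V')\otimes\Lambda^\bullet L^*$ be the Koszul complex, with $(d\xi)(l)=[l,\xi]$. Consider
\begin{gather*}
K^0\longrightarrow K^1\oplus V'\oplus(V^*\otimes\Lambda^2L^*)\longrightarrow K^2,\\
\xi\mapsto(d\xi,\xi(1),0),\qquad(\zeta,\phi,\psi)\mapsto d\zeta+\psi\cdot1 .
\end{gather*}
The first map is injective because $1$ generates $V$, and dually the second is surjective. The middle cohomology $\cE(V,V')$ is thus a $G$-equivariant vector bundle on a product of two Hilbert schemes. Its character at a fixed point is $E_{\lambda\mu}$.

Let $\rho:X_J\to(\C^2)^J$ be the product over the colours of the isospectral Hilbert schemes, with tautological bundles $V_e$. Put
\[
\cV_J=\bigotimes_e(\det V_e)^{k_e}\otimes\bigotimes_h\Sym^\bullet\cE(V_{h'},V_{h''}),\qquad \cF_J=R\rho_*\cV_J .
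\]
Here $\det V_e$ has parity $n_e$, and $\cE$ is odd when $\varepsilon_h=-1$, so that $\Sym^\bullet$ is then an exterior algebra.

By Haiman's theorem \cite{Ha}, $X_J$ is Gorenstein of dimension $2|J|$, and $X_J/\Aut J$ is the product of Hilbert schemes. The locus with $k$ distinct points has codimension $2(|J|-k)$, and the fibres of $\rho$ over it have dimension at most $|J|-k$. Since $\cF_{J,\br}^\vee$ is also the direct image of a vector bundle, $\cF_{J,\br}$ is balanced. By localization on the Hilbert schemes, the series is $\mathcal Z$.

Where $l$ separates $J'$ from $J''$, we have $X_J=X_{J'}\times X_{J''}$. There $V$ and $V'$ split into two summands each, and $\ad l$ is invertible on the off-diagonal part of $\Hom(V,V')$. Write $\zeta=\zeta_0+\zeta_\times$ for the diagonal and off-diagonal parts. The off-diagonal Koszul complex is exact, so
\[
(\zeta,\phi,\psi)\longmapsto\Bigl(\zeta_0,\ \phi-\bigl((\ad l)^{-1}\zeta_\times(l)\bigr)(1),\ \psi\Bigr)
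\]
is an isomorphism $\cE\to\cE_{J'}\oplus\cE_{J''}$. The same formula applies to any number of blocks, so these isomorphisms are associative and commutative. They induce the $\gamma_l$.

This system is not strict, and we need to know how it fails to be. For each arrow and each $f\in R$, the bundle $\cE$ has a section $(0,f,0)$ and a cosection $(\zeta,\phi,\psi)\mapsto\psi(f)$. They act on $\cF_J$ by a multiplication $\mu(f)$, which raises $r_h$, and a contraction $\partial(f)$, which lowers $r_h$. The cosections vanish on the sections, so all these operators supercommute. Under $\gamma_l$, each of them becomes the sum of the same operator on the two factors.

By the equation $d\zeta=-\psi\cdot1$, the difference between $(\ad l)^{-1}\zeta_\times(l)$ and $(\ad l')^{-1}\zeta_\times(l')$ is a scalar multiple of $(\ad l\,\ad l')^{-1}(\psi\cdot1)_\times$. By Cayley--Hamilton, these inverses are polynomials in $\ad l$ and $\ad l'$ whose coefficients are regular functions on the base. Hence
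\begin{equation}\label{eq:twist}
\gamma_{l'}\gamma_l^{-1}=\exp\Bigl(\sum_i\theta_i\,\mu(f_i)\otimes\partial(g_i)+\sum_i\theta'_i\,\partial(g'_i)\otimes\mu(f'_i)\Bigr)
\end{equation}
for some polynomials $f_i,g_i,f_i',g_i'$ and regular functions $\theta_i,\theta_i'$.

\subsection{Filtrations}
A \emph{filtration} of a system consists of equivariant filtrations of all $\cF_J$, indexed by an ordered abelian group. We require them to be finite in each degree, to have balanced quotients, and to make every $\gamma_l$ a filtered isomorphism. The associated graded is a system with the same series.

We construct filtrations by induction on $|J|$. Suppose they are given for smaller sets, and that the automorphisms $\gamma_{l'}\gamma_l^{-1}$ preserve the product filtrations. Pull the product filtrations back along the $\gamma_l$, whose domains cover $U$. The results do not depend on $l$. They agree for two decompositions of $J$, because for a generic $l$ both equal the product filtration for the common refinement. So they descend to an equivariant filtration of $\cF_J|_U$. Taking minimal extensions, we filter $\tau_{<\nu}\cF_J$. We complete the filtration by placing any equivariant filtration of the sheaf $\cH^\nu(\cF_J)$, finite in each degree, at higher indices. All quotients are balanced by Lemma \ref{lem:perv}(1).

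\begin{lem}\label{lem:strict}
There is a strict system with series $\mathcal Z$.
\end{lem}
\begin{proof}
We filter the system above by $\Z^2$, ordered lexicographically. We require that each $\mu(f)$ preserves the filtration, that each $\partial(f)$ lowers it by $(0,1)$, and that only finitely many first coordinates occur for each $J$.

If this holds for smaller sets, then \eqref{eq:twist} preserves the product filtrations, so the construction applies. The requirements hold on $U$, and hence on $\tau_{<\nu}\cF_J$ by Lemma \ref{lem:perv}(4). Choose $i$ larger than all first coordinates which occur there. In $\cH^\nu(\cF_J)$, let the step $(i,k)$ be the subsheaf killed by all products of $k+1$ contractions. This filtration is equivariant. It is finite in each degree because contractions lower the degree, and it is preserved by the $\mu(f)$ because they supercommute with contractions. This completes the induction.

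On the associated graded system, \eqref{eq:twist} induces the identity.
\end{proof}

Suppose given, for each $J$, a graded representation $W_J$ of $\GL_2\times\Aut J$, finite-dimensional in each degree. The corresponding \emph{free} system is
\[
\bigoplus_{\{J_1,\dots,J_k\}}\ \mathop{\boxtimes}_{i=1}^k\ W_{J_i}\otimes\cO_\Delta[1-|J_i|],
\]
where the sum is over the set partitions of $J$. It is strict. Taking cohomology and invariants gives a graded symmetric algebra, so its series is
\begin{equation}\label{eq:free}
\Exp\Bigl[\frac1S\sum_J(-1)^{|J|-1}\operatorname{sch}W_J^{\Aut J}\Bigr],
\end{equation}
where the supercharacter includes the monomials in $z$ and $c$.

\begin{lem}\label{lem:free}
For each $N$, every strict system has the same series as a strict system which is free on sets of size at most $N$.
\end{lem}
\begin{proof}
By induction assume that $\cF$ is free on sets of size less than $N$, and let $|J|=N$. Let $\cG$ be the part of the free system on $J$ given by partitions with $k\ge2$ blocks. The isomorphisms $\gamma_l$ glue to an equivariant isomorphism $\cF_J|_U\cong\cG|_U$.

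A summand of $\cG$ is a vector bundle on $(\C^2)^k$ placed in degree $N-k<\nu$. Its local cohomology along $\Delta$ lies in degree $N+k-2>\nu$. Hence $\cG=\tau_{<\nu}Rj_*j^*\cG$, where $j$ is the inclusion of $U$. Adjunction now gives a morphism $\tau_{<\nu}\cF_J\to\cG$ which is an isomorphism on $U$. It is surjective by Lemma \ref{lem:perv}(2).

By parts (1) and (3) of that lemma, $\cF_J$ has a $\Z$-filtration with quotient $\cG$ at index $0$ and quotients $W\otimes\cO_\Delta[-\nu]$ at the other indices. Give the smaller sets the trivial filtration at index $0$, and extend to larger sets by the construction above. The associated graded system is strict and free on sets of size at most $N$.
\end{proof}

By Lemmas \ref{lem:strict} and \ref{lem:free}, $\mathcal Z$ agrees with a series \eqref{eq:free} to any given order in $z$. The sign of each term there is $(-1)^{|J|-1}$ times its parity. This proves Theorem \ref{thm:fact}.

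\section{Refined Gopakumar--Vafa invariants}

\begin{thm}\label{thm:main}
For every diagram, every slope $\sigma$ and every $\bd\ne0$,
\[
\Omega^\sigma_\bd=(-1)^{\sB\cdot[\bd]+1}\sum_{j,k}n_{j,k}\,\chi_j(q)\,y^k
\]
with non-negative integers $n_{j,k}$, almost all zero. Moreover $n_{j,k}=0$ unless $2j+k+1\equiv\sB\cdot[\bd]\pmod2$.
\end{thm}
\begin{proof}
First take the setting of Section \ref{sec:strips}. By Proposition \ref{prop:strips}, $Z_\cT$ is $\Exp[-\sum\epsilon_v\epsilon_{v'}c_{vv'}/S]$ times a series $\mathcal Z$. Its colours are the vertical edges, with $k_e=-m_e-1$ and $z_e=y^{-m_e}Q_e$. Its arrows are the pairs $v<v'$, with signs $\epsilon_v\epsilon_{v'}$. By Theorem \ref{thm:fact} and \eqref{eq:eps}, $y\Omega^\sigma_\bd$ is $(-1)^{\sB\cdot[\bd]+1}$ times a finite sum of characters of $\GL_2$, each multiplied by a power $y^i$ with $i\equiv\sB\cdot[\bd]$. An irreducible character of $\GL_2$ has the form $\chi_j(q)y^k$ with $k\equiv2j$. The statement follows in this case.

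Next let $\cT$ be arbitrary, and let $\sigma$ be lexicographic in some basis. Choose coordinates in which $\sigma$ is the slope of Section \ref{sec:strips}; this does not change $\sB\cdot[\bd]\equiv\sum m_ed_e$. Extend $\cT$ to a triangulation of a large rectangle using all its lattice points. We recover $Z_\cT$ by setting the new edge variables to zero, so it suffices to treat the rectangle. Any two such triangulations are connected by flips in strictly convex quadrilaterals \cite[\S3.4]{DRS}, and here these are parallelograms. By Theorem \ref{thm:flop} and $[\bd^+]=[\bd]$, flips preserve the statement. So we may pass to a triangulation by strips.

Finally let $\sigma$ be arbitrary. The order of $\Omega^\sigma_\bd$ in $q$ is at least $-C$, with $C$ independent of $\sigma$. For lexicographic slopes, the symmetry $q\leftrightarrow q^{-1}$ then bounds the degree by $C$. Any finite set of coefficients of $\Omega^\sigma_\bd$ depends on the signs of finitely many weights, and some lexicographic slope gives the same signs. Hence $\Omega^\sigma_\bd$ also has degree at most $C$, and it equals $\Omega^{\sigma'}_\bd$ for a lexicographic $\sigma'$.
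\end{proof}

To return to stable pairs we use two known results. Kuhn, Liu and Thimm \cite{KLT} proved that, for a smooth quasi-projective toric threefold, $\PT(X)$ is the K-theoretic Donaldson--Thomas series divided by its degree zero part. By localization \cite{MNOP,NO}, the Donaldson--Thomas series is a sum over ideals. Here $T_I=\sum_i(w_i-\bar\kappa\bar w_i)$ with no $w_i$ a power of $\kappa$, and $I$ contributes
\[
p^{n(I)}Q^{[\bd(I)]}\prod_i\Bigl(-\frac{(\kappa w_i)^{1/2}-(\kappa w_i)^{-1/2}}{w_i^{1/2}-w_i^{-1/2}}\Bigr).
\]
Send the $\sigma$-positive weights to infinity with $\kappa$ fixed. The product tends to $\eta^{\ind I}$, so coefficientwise
\begin{equation}\label{eq:lim}
\lim_\sigma\Omega_\beta=\sum_{[\bd]=\beta}\Omega^\sigma_\bd .
\end{equation}
The sum is finite because $X$ is quasi-projective.

\begin{cor}\label{cor:main}
Let $X$ be a smooth quasi-projective toric Calabi--Yau threefold and $\beta\neq0$ a curve class. Assume one of the following:
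\begin{enumerate}
\item all curves of class $\beta$ lie in a fixed compact subset of $X$;
\item the diagram of $X$ triangulates a convex polygon $P$, and the relation $\beta$ is not supported on a single side of $P$.
\end{enumerate}
Then $\Omega_\beta$ has the form \eqref{eq:spins} with integers $N^\beta_{j_L,j_R}$, almost all zero. These integers satisfy the parity rule and the inequalities \eqref{eq:partial}.
\end{cor}
\begin{proof}
In case (1) we use the rigidity argument of \cite{NO}. The spaces $P_n(X,\beta')$ are proper whenever $\beta-\beta'$ is effective or zero. So each coefficient of $\Omega_\beta$ is a Laurent polynomial in the torus weights and $y$. It has a finite limit for every slope, and therefore depends on $y$ only. Thus $\Omega_\beta$ equals the right side of \eqref{eq:lim} for every $\sigma$. Reversing $\sigma$ replaces $y$ by $y^{-1}$, so $\Omega_\beta$ is symmetric in $y$. Theorem \ref{thm:main} now gives \eqref{eq:spins} and the parity rule. The sums in \eqref{eq:partial} are sums of the numbers $n_{j_L,k}$ for a suitable $k$, so they are non-negative.

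We reduce case (2) to case (1). Choose a convex lattice polygon $P'$ with primitive sides containing $P$ in its interior, for example with vertices $(\pm N,0)$, $(0,\pm(N+1))$. Choose heights $\omega\ge0$ on the lattice points of $P'$ which vanish exactly on $P$ and make every other point a vertex of the lower convex hull. One can take a sum of functions $\max(0,|x-x_0|^2-r^2)$ over suitable discs containing $P$. After a small perturbation, the non-zero heights are linearly independent over $\mathbb Q$.

In the resulting subdivision, an affine relation among the lattice points of a cell can involve only points of $P$. So each cell other than $P$ is a unimodular triangle, or a triangle of height one over a side of $P$. Add to $\omega$ a small multiple of heights defining an ample divisor on $X$. This refines the subdivision to the diagram of a quasi-projective $X'\supset X$. Since the sides of $P'$ are primitive, $X'$ resolves an isolated affine singularity, and all its classes satisfy (1).

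We have $\omega([e])\ge0$, with equality exactly for the edges interior to a cell. By localization, the part of $\PT(X')$ in classes killed by $\omega$ is the product of the series of the cells. The cells other than $P$ carry only classes supported on a side of $P$. Hence $\Omega_\beta(X)=\Omega_\beta(X')$.
\end{proof}

\end{document}
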